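\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Steady States with Large Forces]{Existence of Steady-State Solutions with Finite Energy for the Navier-Stokes Equation in the Whole Space with Large Forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the steady-state Navier-Stokes equation in $\R^3$ with no smallness assumption on the force. For $12/5\le q<3$ we show that a divergence free force $f\in L^2$ admits a weak solution in $L^2\cap L^q$ if and only if $f\in\dot H^{-2}$. At $q=3$ such solutions would have finite Dirichlet integral. We reach this endpoint, at every viscosity, for a class of axisymmetric forces which drive two opposite jets; for general forces it remains open. The two results are linked by a nonzero solution of the unforced equation which is smooth away from one point and lies in $L^q$ for all $3/2<q<3$.
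\end{abstract}

\maketitle

\section{Introduction}
A viscous incompressible fluid subject to a force $f$ moves according to the Navier-Stokes equations
\[
u_t+u\cdot\nabla u+\nabla p=\nu\triangle u+f,\qquad \nabla\cdot u=0 .
\]
This paper concerns flows which fill $\R^3$ and do not change in time. They solve
\begin{equation}\label{SNS}
U\cdot\nabla U+\nabla p=\nu\triangle U+f,\qquad\nabla\cdot U=0 .
\end{equation}
In a bounded domain the natural estimate for $\|\nabla U\|_2$ also controls the energy $\|U\|_2^2$, however large $f$ is. In the whole space it only places $U$ in $L^6$, and finite energy has so far been obtained by treating the nonlinear term as a perturbation. Our goal is to construct solutions with finite energy when the ratio of $f$ to $\nu$ is arbitrary.

\subsection{Statement of Results}
Solutions with finite Dirichlet integral go back to Leray \cite{Leray}. Bjorland and Schonbek \cite{BS} proved that (\ref{SNS}) has a unique solution in $H^1_\sigma$ if $f$ is small in $L^2\cap\dot H^{-1}$ and satisfies
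\begin{itemize}
\item[(A)] $\hat f$ vanishes in a neighborhood of the origin.
\end{itemize}
Bjorland, Brandolese, Iftimie and Schonbek \cite{BBIS} showed that, when $\triangle^{-1}f$ is small in $L^{3,\infty}$, the small solution has finite energy exactly when
\begin{itemize}
\item[(B)] $|\xi|^{-2}\hat f\in L^2$.
\end{itemize}
They also record as open the construction of solutions obeying the energy equality for large $f$. Small solutions in other critical spaces are found in \cite{KKS} and \cite{PP}. For large axisymmetric forces without swirl the preprint \cite{Note} states the bound $|U|\le C/(1+|x|)$. That rate does not give finite energy, and we do not use it.

A second line of work uses convex integration to produce rough solutions with $f=0$. Luo \cite{Luo} did this on tori of dimension at least four, and Zhao \cite{Zhao} recently found compactly supported solutions in $L^2(\R^3)$ by means of a logarithmic gain. We know of no earlier nonzero example in $L^2\cap L^q(\R^3)$ with $q>2$.

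As in \cite{Zhao}, we call $U\in L^2_\sigma$ a \textit{weak solution} if
\begin{equation}\label{weak}
\int U\otimes U:\nabla\phi+\nu\,U\cdot\triangle\phi+f\cdot\phi=0
\end{equation}
for all smooth divergence free $\phi$ of compact support. For $U\in H^1_\sigma$ this is the definition in \cite{BS}. Our first theorem removes both (A) and the smallness assumption.

\begin{Theorem}\label{general}
Let $\nu>0$, $f\in L^2_\sigma$ and $12/5\le q<3$. Then (\ref{SNS}) has a weak solution $U\in L^2_\sigma\cap L^q$ if and only if $f$ satisfies (B). In that case there are infinitely many such solutions, and each has $\nabla U\in L^2+L^{q/2}$.
\end{Theorem}

\begin{Remark}\label{open}
Weak solutions in $L^2\cap L^3$ belong to $H^1_\sigma$ (see Remark \ref{endpoint}). The case $q=3$ would therefore be the existence theorem of \cite{BS} for all forces, and \textit{we do not prove it in that generality}. The solutions of Theorem \ref{general} are not claimed to have finite Dirichlet integral. For uniqueness the range of $q$ is sharp: a small force has only one solution in $L^2\cap L^3$.
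\end{Remark}

We do reach the endpoint for one class of large forces. Use cylindrical coordinates $(r,\theta,z)$ and call a field \textit{symmetric} if $U(Ox)=OU(x)$ for every orthogonal matrix with $Oe_z=\pm e_z$. Thus $U=U^re_r+U^ze_z$ is axisymmetric without swirl, $U^r$ is even in $z$, and $U^z$ is odd in $z$.

\begin{Theorem}\label{jets}
Let $f\in C_0^\infty$ be symmetric, with $\partial_zf^r-\partial_rf^z\ge0$ for $z>0$. For every $\nu>0$, (\ref{SNS}) has a smooth symmetric solution with $|\nabla^jU|\le C_j(1+|x|)^{-2-j}$ for all $j$. In particular $U\in H^1_\sigma$ and $\nu\|\nabla U\|_2^2=\int f\cdot U$.
\end{Theorem}

An example is $f=F(r,z)e_z$ with $F$ odd in $z$ and nonincreasing in $r$ for $z>0$. It drives two jets in opposite directions. Letting their strength tend to infinity gives the following solution.

\begin{Theorem}\label{singular}
For $f=0$ there is a symmetric weak solution $W\neq0$ in $\R^3$ which is smooth away from the origin and satisfies
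\begin{equation}\label{Wbound}
|W(x)|\le C_\alpha|x|^{-1-\alpha}\quad\text{for all }x\ne0\text{ and all }0<\alpha\le1 .
\end{equation}
The matrix $\int W\otimes W$ is not a multiple of the identity.
\end{Theorem}

\begin{Remark}
An isolated singularity is removable if the velocity is $o(|x|^{-1})$ or lies in $L^3$, see \cite{KK}. Theorem \ref{singular} shows that neither exponent can be improved, even when the singularity exerts no force. Landau's solutions, by contrast, are driven by a point force and have infinite energy.
\end{Remark}

The picture behind the proofs is due to Schneider \cite{Sch}, whose formal asymptotics show that a strong jet leaving a wall slowly loses its momentum to the flow it entrains. In Section 3 we show that the loss does occur, which proves Theorem \ref{jets}. In Section 4 we show that it is slow, which proves Theorem \ref{singular}. In Section 5 small copies of $W$ are used to cancel the error of an approximate solution, which proves Theorem \ref{general}.

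Several tools are borrowed. The sign condition on the vorticity was exploited for the Euler equations by Choi and Jeong \cite{CJ}. The cancellation in Theorem \ref{morrey} is Delort's \cite{Del}. The function $\Lambda$ in Lemma \ref{thin} is an axisymmetric version of one introduced by Amick \cite{Am} for plane flows. Combining a one-sided bound on the head pressure with weighted identities follows Frehse and R\r{u}\v{z}i\v{c}ka \cite{FR}. The successive removal of an error stress follows convex integration \cite{DS}, with $W$ in place of oscillating building blocks.

\subsection{Notation}
Integrals without a domain are over $\R^3$, and $C,c$ are positive constants which may change from line to line. We write $\cV$ for the divergence free fields in $C_0^\infty$, and $L^2_\sigma$, $H^1_\sigma$ for its closures in $L^2$, $H^1$. The Leray projector is $\mathbb P$, the ball of radius $R$ about $0$ is $B_R$, and $\jx=(1+|x|^2)^{1/2}$. Also
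\[
\Pi=\{z=0\},\qquad H=p+\tfrac12|U|^2,\qquad E(R)=\frac1R\int_{B_R}|U|^2 .
\]
Components carry superscripts, while the subscripts $r,z$ on scalars denote derivatives. We pass to subsequences without comment.

\section{Preliminaries}
Dividing $U$ by $\nu$, and $p,f$ by $\nu^2$, we take $\nu=1$. To \textit{rescale by $\lambda$} is to pass to $\lambda U(\lambda x)$, $\lambda^2p(\lambda x)$, $\lambda^3f(\lambda x)$. This replaces $E(R)$ by $E(\lambda R)$.

\subsection{General Flows}
If $f$ satisfies (B) or lies in $C_0^\infty$, then $U\in L^2_\sigma$ is a weak solution exactly when
\begin{equation}\label{mild}
U=U_0+\cB(U\otimes U),\qquad U_0=(-\triangle)^{-1}\mathbb Pf,\quad \cB=\triangle^{-1}\mathbb P\dv .
\end{equation}
The kernel of $\cB$ is homogeneous of degree $-2$ and smooth away from $0$, and $\cB$ annihilates scalar functions times the identity. It maps $L^1\to L^{3/2,\infty}$, $L^{6/5}\to L^2$ and $L^1\cap L^\infty\to L^\infty$, and $\nabla\cB$ is bounded on $L^t$ for $1<t<\infty$. If $|T|\le\jx^{-7/2}$ then $|\cB T|\le C\jx^{-2}$. If $f\in C_0^\infty$ has mean zero then $|U_0|\le C\|f\|_\infty\jx^{-2}$, with $C$ depending on the support.

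For smooth decaying solutions, the energy equality and the $L^2$ theory of the Stokes system give
\begin{equation}\label{apriori}
\begin{gathered}
\|\nabla U\|_2\le C\|f\|_{6/5},\qquad \|\nabla^2U\|_2+\|\nabla p\|_2\le C(\|f\|_2+\|\nabla U\|_2^3),\\
\|\nabla^2p\|_2\le C(\|\nabla f\|_2+\|\nabla U\|_2^{1/2}\|\nabla^2U\|_2^{3/2}).
\end{gathered}
\end{equation}
Agmon's inequality $\|h\|_\infty^2\le C\|\nabla h\|_2\|\nabla^2h\|_2$ then bounds $U$ and $p$. We also need interior estimates with polynomial constants.

\begin{Lemma}\label{reg}
Let $U$ be a smooth solution with $f=0$ in $B(x_0,R)$ and $\int_{B(x_0,R)}|U|^2\le MR$. Then in $B(x_0,R/2)$,
\[
R^{1+j}|\nabla^jU|\le C_j\min\{1,M^{1/2}\}(1+M)^{3j+3}.
\]
\end{Lemma}
\begin{proof}
Take $x_0=0$, $R=1$ and $3/4\le s<t\le1$. Use the local energy equality, estimating the pressure on $B_t$ by duality with Bogovskii's operator \cite[Ch.~III]{Galdi}. With norms taken over $B_t$,
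\[
\int_{B_s}|\nabla U|^2\le\frac C{t-s}\left(\|U\|_3^3+\|U\|_2\|\nabla U\|_2\right)\le\frac12\|\nabla U\|_2^2+\frac{C(M+M^3)}{(t-s)^4},
\]
because $\|U\|_3^3\le CM^{3/4}\|\nabla U\|_2^{3/2}+CM^{3/2}$. Iterating in $s$ and $t$ gives $\|U\|_{L^6(B_{3/4})}^2\le C(M+M^3)$. Rescale a ball of radius $\frac14(1+M)^{-3}$ centered in $B_{1/2}$ to unit size. The $L^6$ norm becomes at most $C\min\{1,M^{1/2}\}$. As $L^6$ is subcritical, interior Stokes estimates give the same bound for every derivative.
\end{proof}

The following fact will be used several times.
\begin{itemize}
\item[(L)] If $u$ is divergence free, curl free off the $z$-axis, and $\int_{B_R}|u|^2\le CR$ for all $R$, then $u=0$.
\end{itemize}
Indeed, a line has zero capacity, so $u$ is curl free everywhere and hence harmonic.

\subsection{Symmetric Flows}
A symmetric flow has a stream function $\psi$ which vanishes on the axis:
\[
U^r=-\psi_z/r,\qquad U^z=\psi_r/r,\qquad \partial_zU^r-\partial_rU^z=r\Omega .
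\]
We regard smooth functions of $(r,z)$, even in $r$, also as functions on $\R^5=\R^4\times\R$, where the Laplacian is $\triangle_5=\partial_r^2+\frac3r\partial_r+\partial_z^2$. Then $\Omega$ is odd in $z$, and for decaying flows
\begin{gather}
-\triangle_5\Omega+U\cdot\nabla\Omega=g:=(\partial_zf^r-\partial_rf^z)/r,\label{vort}\\
\frac\psi{r^2}(\mathbf x)=c\int_{\R^5}\frac{\Omega(\mathbf y)}{|\mathbf x-\mathbf y|^{3}}\,d\mathbf y .\label{biot}
\end{gather}
Equation (\ref{SNS}) itself reads
\begin{equation}\label{bern}
H_r=-\Omega\psi_r+r\Omega_z+f^r,\qquad H_z=-\Omega\psi_z-r\Omega_r-2\Omega+f^z .
\end{equation}
For a smooth axisymmetric function $\chi$ we use the divergence free test field
\[
\phi_\chi=-\tfrac r2\chi_z\,e_r+(\chi+\tfrac r2\chi_r)\,e_z .
\]

\begin{Definition}
A flow is \textit{admissible} if it is a smooth symmetric solution with a symmetric force in $C_0^\infty$, $U=O(|x|^{-2})$, and $\Omega\ge0$ for $z>0$.
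\end{Definition}

By Lemma \ref{reg} an admissible flow has $\nabla^jU=O(|x|^{-2-j})$, and we normalize $p=O(|x|^{-3})$. By (\ref{biot}), $\psi\ge0$ for $z>0$. Let $\phi$ be smooth, divergence free and constant outside a compact set. Integrating by parts in the upper half space, and using $U^z=\partial_zU^r=0$ on $\Pi$, we find
\begin{equation}\label{half}
-\int_\Pi p\,\phi^z=\int_{z>0}\left(U\otimes U:\nabla\phi+U\cdot\triangle\phi+f\cdot\phi\right)+\int_\Pi U\cdot(\partial_z\phi-\nabla\phi^z).
\end{equation}
In particular $-\int_\Pi p=\int_{z>0}f^z$.

\begin{Lemma}\label{plane}
Let $U$ be admissible.
\begin{itemize}
\item[(i)] If $f=0$ on $\Pi\cap\{r\ge R\}$, then $H\le0$ on that set.
\item[(ii)] If $f=0$ outside $B_R$, then $\int_{\Pi\setminus B_{2R}}|U|^2\le C(1+E(2R))$.
\item[(iii)] For each compact $K\subset\{r>0\}$ there is a compact annulus $A_K\subset\Pi\setminus\{0\}$ with $\int_K|\Omega|\le C_K\|U\|_{L^2(A_K)}$. Neither $A_K$ nor $C_K$ depends on $U$.
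\end{itemize}
\end{Lemma}
\begin{proof}
On the set in (i), (\ref{bern}) gives $H_r=r\Omega_z\ge0$, and $H\to0$ at infinity.

For (ii) take $R=1$ and $\chi=\zeta(|x|)^4$, where $\zeta$ increases from $0$ on $[0,1]$ to $1$ on $[2,\infty)$. Then $\phi_\chi^z\ge\zeta^4$ and $|\nabla\phi_\chi|\le C\zeta^21_{B_2}$. By (i) and (\ref{half}),
\[
\frac12\int_\Pi|U|^2\zeta^4\le C(1+E(2))+C\int_{\Pi\cap B_2}|U|\zeta^2 ,
\]
and the last term is absorbed by Cauchy's inequality.

For (iii), (\ref{biot}) shows that on $\Pi$
\[
|U|=c\,r\int_{\mathbf y_5>0}\mathbf y_5|\mathbf x-\mathbf y|^{-5}\,\Omega(\mathbf y)\,d\mathbf y .
\]
This is the Poisson kernel of the half space in $\R^5$. Its integral in $\mathbf x$, over an annulus containing a neighborhood of the projection of $K$, is bounded below for $\mathbf y\in K\cap\{z>0\}$.
\end{proof}

The next lemma says that one small scale is enough for decay.

\begin{Lemma}\label{ext}
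There is an $\epsilon_*>0$ such that, if $U$ is admissible, $f=0$ outside $B_{R/4}$ and $E(R)\le\epsilon_*$, then $|U|\le CR|x|^{-2}$ for $|x|\ge R$.
\end{Lemma}
\begin{proof}
Take $R=1$. By Lemma \ref{reg}, $U$ and $\nabla p$ are $O(\epsilon_*^{1/2})$ in every $C^j$ norm on the shell $\{1/2\le|x|\le3/4\}$. Cut off $U$ and $p-\text{const}$ across the shell, and restore the divergence with a symmetric Bogovskii corrector. We obtain a solution $V\in H^1_\sigma$, equal to $U$ for $|x|\ge3/4$, whose force is supported in the shell and is $O(\epsilon_*^{1/2})$. This force is symmetric, so it has mean zero. A contraction for (\ref{mild}) in the norm $\sup\jx^2|\cdot|$ gives a solution $V'\in H^1_\sigma$ with the same force and $|V'|\le C\epsilon_*^{1/2}\jx^{-2}$. Testing the difference of the equations with $V-V'$ gives $\|\nabla(V-V')\|_2^2\le C\|V'\|_3\|\nabla(V-V')\|_2^2$. Hence $V=V'$ when $\epsilon_*$ is small.
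\end{proof}

\section{$L^2$ Bounds for Symmetric Stationary Solutions}
In Subsection 3.1 we describe limits of flows whose scaled energy is large. Subsection 3.2 rules out these limits and bounds $E$, and Subsection 3.3 deduces Theorem \ref{jets}.

\subsection{Limits of the Stress}
Suppose $U_k$ are admissible and, for some $\sigma\in[0,1)$,
\begin{equation}\label{envelope}
E_k(1)=M_k\to\infty,\qquad E_k(R)\le CM_kR^{-\sigma}\quad\text{for all }R>0 .
\end{equation}
Put $u_k=M_k^{-1/2}U_k$. Then $u_k\otimes u_k$ converges to a measure $T$ with values in the nonnegative matrices, and
\begin{equation}\label{Tgrowth}
T\ne0,\qquad \tr T(B_R)\le CR^{1-\sigma},\qquad T(\{0\})=0 .
\end{equation}

\begin{Lemma}\label{axis}
If $T$ is supported on the axis, then $T=\mathrm{diag}(b,b,a)$ with $a\ge2b\ge0$, and $\int\nabla\phi_\chi:dT=\int\chi_z\,d(a-b)$.
\end{Lemma}
\begin{proof}
The form of $T$ follows from rotation invariance, and the last identity is then a direct computation. By hypothesis $u_k\to0$ in $L^2_{loc}$ off the axis, so $u_k\to0$ in $L^{6/5}_{loc}(\R^3)$. Let $\kappa\ge0$ be an axisymmetric cutoff supported in $\{z>0\}$, and set
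\[
v_k=\curl(-\triangle)^{-1}(\kappa\curl u_k)=\kappa u_k-\nabla\triangle^{-1}(u_k\cdot\nabla\kappa)-\curl(-\triangle)^{-1}(\nabla\kappa\times u_k).
\]
Then $\|v_k-\kappa u_k\|_2\to0$. The field $v=v_k$ is axisymmetric without swirl. Let $\tilde\psi$ and $\tilde\Omega$ be its $\psi$ and $\Omega$, so that $\tilde\Omega\ge0$ has compact support. Multiply the $z$ component of $\dv(v\otimes v)-\frac12\nabla|v|^2=\tilde\Omega\nabla\tilde\psi$ by $z$, use (\ref{biot}), and symmetrize:
\[
\frac12\int(v^z)^2-(v^r)^2=-\int z\,\tilde\Omega\tilde\psi_z=c\iint\frac{(\mathbf x_5-\mathbf y_5)^2}{|\mathbf x-\mathbf y|^5}\tilde\Omega(\mathbf x)\tilde\Omega(\mathbf y)\,d\mathbf x\,d\mathbf y\ge0 .
\]
In the limit $\int\kappa^2\,d(a-2b)\ge0$. Reflection and (\ref{Tgrowth}) finish the proof.
\end{proof}

\subsection{A Scale Invariant Bound}
\begin{Theorem}\label{morrey}
There is an absolute constant $C$ such that every admissible flow satisfies
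\[
\sup_{R>0}E(R)\le CP,\qquad P=1+\|f\|_1+\int_\Pi\left(|p|+|U|^2\right).
\]
\end{Theorem}
\begin{proof}
Otherwise there are admissible flows with $M_k=\max E_k$ and $M_k/P_k\to\infty$. Since $P$ is scale invariant, we may assume (\ref{envelope}) with $\sigma=0$. Let $T^+$ be the limit of $1_{\{z>0\}}u_k\otimes u_k$. Then $T$ is the sum of $T^+$ and its mirror image. Dividing (\ref{half}) by $M_k$ gives
\begin{equation}\label{euler}
\int\nabla\phi:dT^+=0=\int\nabla\phi:dT\qquad\text{for all }\phi\in\cV .
\end{equation}
By Lemma \ref{plane}(iii), $\curl u_k\to0$ in $L^1_{loc}$ off the axis. By (L), $u_k\rightharpoonup0$ in $L^2_{loc}$.

We now use Delort's cancellation in the half plane $r>0$, with complex coordinate $w=r+iz$. Put $F_k=\kappa(u_k^r-iu_k^z)$, where $\kappa$ is a cutoff in this half plane. Then $\partial_{\bar w}F_k=\mu_k+h_k$, where both terms are supported in a fixed compact set, $\|\mu_k\|_1\to0$, and $h_k\rightharpoonup0$ in $L^2$. So $F_k$ differs from the Cauchy transform of $\mu_k$ by a term tending to zero in $L^2_{loc}$. For a test function $\eta$ we have
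\[
\int\frac{\eta(w)\,dr\,dz}{(w-y)(w-y')}=\frac{G(y)-G(y')}{y-y'},\qquad G(y)=\int\frac{\eta(w)\,dr\,dz}{w-y},
\]
and this kernel is bounded because $G$ is Lipschitz. Hence $\int\eta F_k^2\,dr\,dz\to0$. In other words $(u_k^r)^2-(u^z_k)^2$ and $u^r_ku^z_k$ tend to zero in distributions, so
\[
T=\tau\,(I-e_\theta\otimes e_\theta)\quad\text{off the axis}
\]
for some axisymmetric measure $\tau\ge0$.

For $\chi$ supported off the axis, $\int\nabla\phi_\chi:dT=\frac12\int\chi_z\,d\tau$. By (\ref{euler}), $\tau$ is invariant under vertical translations. So $T$ gives no mass to $\Pi$, and $T^+=1_{\{z>0\}}T$. By (\ref{euler}) again, $1_{\{z>0\}}\tau$ is also invariant, which forces $\tau=0$.

Lemma \ref{axis} now applies, and (\ref{euler}) says that $1_{\{z>0\}}(a-b)$ has zero derivative on the whole axis. Thus $a=b$. Since $a\ge2b$ we get $T=0$, contradicting (\ref{Tgrowth}).
\end{proof}

\subsection{Existence}
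\begin{proof}[Proof of Theorem \ref{jets}]
Rescale so that $f$ is supported in $B_1$. Let $\mathcal Y$ be the space of continuous symmetric divergence free fields with norm $\sup\jx^{7/4}|U|$. The map $U\mapsto\cB(U\otimes U)$ is compact on $\mathcal Y$, since it sends bounded sets to equicontinuous sets bounded by $C\jx^{-2}$. Consider
\begin{equation}\label{homotopy}
U=tU_0+\cB(U\otimes U),\qquad0\le t\le1 .
\end{equation}
Solutions in $\mathcal Y$ are smooth and $O(|x|^{-2})$. They are admissible by the maximum principle for (\ref{vort}) in $\{z>0\}$. At $t=0$ the only solution is $0$, and its Leray-Schauder index is $1$. It therefore suffices to bound all solutions of (\ref{homotopy}) in $\mathcal Y$.

By (\ref{apriori}), $\|U\|_\infty+\|p\|_\infty\le C(f)$. On $\Pi\setminus B_1$ we have $p\le-\frac12|U|^2$ by Lemma \ref{plane}(i), while $-\int_\Pi p=t\int_{z>0}f^z$. Hence $P\le C(f)$, and $E\le C(f)$ by Theorem \ref{morrey}.

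We claim there is an $R_1(f)$ such that each solution has $E(R)\le\epsilon_*$ for some $R\in[4,R_1]$. If not, for every $k$ there is a solution with $E>\epsilon_*$ on $[4,4^{k^2}]$. For one of the radii $R_k=4^{jk}$, $1\le j\le k$, the integral of $|U|^2$ over $\Pi\cap\{2^{-k}R_k<|x|<2^kR_k\}$ is at most $C(f)/k$. Rescale by $R_k$. By Lemma \ref{reg} and the bound on $E$, the rescaled flows converge smoothly away from $0$ and strongly in $L^2_{loc}(\R^3)$. The limit has $E(1)\ge\epsilon_*$. But it is curl free off the axis by Lemma \ref{plane}(iii), so it vanishes by (L). This proves the claim.

Lemma \ref{ext} now gives $|U|\le CR_1|x|^{-2}$ for $|x|\ge R_1$. With the bound on $\|U\|_\infty$, this is the required estimate.
\end{proof}

\section{A Stationary Solution with One Singular Point}
In this section the force is two thin jets of strength $k\to\infty$. Subsections 4.1 and 4.2 give upper bounds for the vorticity and the head pressure. Subsection 4.3 uses them to show that $E$, while it is large, decays more slowly than any power of $R$. In Subsection 4.4 we pass to the limit.

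\subsection{Decay of $\Omega$}
We need the exponent $2$ in the next lemma. The larger exponent given by Lemma \ref{reg} would not be enough.

\begin{Lemma}\label{sharp}
Let $U$ be admissible, with $f=0$ outside $B_{R_0}$ and $E(R)\le M$ for all $R\ge R_0$, where $M\ge2$. For every $\eta>0$,
\[
|\Omega|\le C_\eta M^{2+\eta}|x|^{-3}\qquad\text{for }|x|\ge C_\eta R_0 .
\]
\end{Lemma}
\begin{proof}
Lemma \ref{reg} gives $|\Omega|\le CM^9|x|^{-3}$ and $|\nabla\Omega|\le CM^{12}|x|^{-4}$ for $|x|\ge4R_0$. Suppose $|\Omega|\le\mu|x|^{-3}$ for $|x|\ge R_1$, where $R_1\ge4R_0$ and $\mu\ge M^2$. We show that for $|x|\ge8R_1$ one may replace $\mu$ by
\[
\mu'=C\mu^{5/6}M^{1/3}(\log M)^{1/2}.
\]
The map $s\mapsto\frac56s+\frac13$ contracts to $2$, so finitely many such steps prove the lemma.

Rescale so that the point in question has $|x_0|=8$. Put $A=\{2<|x|<7\}$ and $\delta=\mu^{-1/3}M^{1/6}<1$. Take a cutoff $\kappa(r,z)$ equal to $1$ on $A\cap\{r>\delta\}$, supported in $\{1<|x|<8,\ r>\delta/2\}$, with $|\nabla\kappa|\le C/r$. By Cauchy-Schwarz and Lemma \ref{plane}(ii),
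\[
\iint_{z>0}\kappa\,r\Omega\,dr\,dz=\iint_{z>0}(U^z\kappa_r-U^r\kappa_z)\,dr\,dz-\int\kappa U^r|_{z=0}\,dr\le\frac{CM^{1/2}}\delta .
\]
Thus $\int_{A\cap\{r>\delta\}}|\Omega|\le CM^{1/2}/\delta$. Splitting $A$ at $r=\delta$,
\[
\int_A\Omega^2(1+|U|)\le C\mu^2\delta M^{1/2}+C\mu^{3/2}(M^{1/2}/\delta)^{1/2}M^{1/2}\le C\mu^{5/3}M^{2/3}.
\]
Multiply (\ref{vort}) by $\Omega\zeta$, where $\zeta(|x|)\ge0$ is supported in $A$ and equals $1$ for $3\le|x|\le6$, and integrate over $\R^3$:
\[
\int|\nabla\Omega|^2\zeta+2\pi\int_{r=0}\Omega^2\zeta\,dz=\int\Omega^2\left(\tfrac12\triangle\zeta+\tfrac12U\cdot\nabla\zeta-\zeta_r/r\right)\le C\mu^{5/3}M^{2/3}.
\]
So $\int_{|x|=\rho}|\nabla\Omega|^2\le C\mu^{5/3}M^{2/3}$ for some $\rho\in[3,6]$. On this sphere $\Omega$ is axisymmetric and vanishes at the equator. Integrating along a meridian and using Cauchy-Schwarz gives $|\Omega|\le\mu'$ at angular distance at least $M^{-12}$ from the poles. The bound on $\nabla\Omega$ extends this to the polar caps. The maximum principle in $\{|x|>\rho,\ z>0\}$ then gives $|\Omega(x_0)|\le\mu'$.
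\end{proof}

\subsection{The Head Pressure of Thin Jets}
\begin{Lemma}\label{thin}
For each $k\ge1$ there is an admissible flow $U_k$ with force $Fe_z$ supported in $B_{5/2}\cap\{|z|\ge1/2\}$, where $F\ge0$ for $z>0$ and $\int_{z>0}F=k$, such that
\begin{equation}\label{amick}
H(x)\le H(he_z)+2h|\Omega(x)|\qquad\text{for all }x\in\R^3,\ h\ge4 .
\end{equation}
\end{Lemma}
\begin{proof}
Fix a smooth even function $\beta$, supported in $[-1,1]$ and nonincreasing on $[0,1]$, with $2\pi\int_0^1\beta r\,dr=1$. Let $\beta_\delta(z)$ be the mollification of $1_{[1,2]}-1_{[-2,-1]}$ at scale $\delta$, and put
\[
F=k\delta^{-2}\beta(r/\delta)\beta_\delta(z).
\]
Let $U$ be the admissible flow given by Theorem \ref{jets}, and let $\Sigma$ be the support of $F$ in $\{z>0\}$. We will choose $\delta=\delta(k)$ small.

The norms $\|f\|_{6/5}$, $\|f\|_2$, $\|\nabla f\|_2$ are at most $C_k$ times $\delta^{-1/3}$, $\delta^{-1}$, $\delta^{-2}$. By (\ref{apriori}),
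\[
\|U\|_\infty\le C_k\delta^{-2/3},\qquad\|H\|_\infty\le C_k\delta^{-3/2}.
\]
Dilate the variables in $\R^5$ by $1/\delta$ about a point of $\Sigma$. By (\ref{vort}), $\delta^2\Omega$ becomes a nonnegative solution of an elliptic equation whose drift is at most $\delta\|U\|_\infty\le1$. Its source $\delta^4g$ is nonnegative, and is at least $c$ on a ball of fixed radius at bounded distance. Comparison with a paraboloid on that ball, followed by the weak Harnack inequality \cite[Theorem 8.18]{GT}, gives $\Omega\ge c\delta^{-2}$ on $\Sigma$. So for small $\delta$ we have $H\le\Omega$ and $\psi\le1$ on $\Sigma$.

For $h\ge4$ define
\[
\vartheta=\psi+2z-2h,\qquad\Lambda=H+\vartheta\,\Omega .
\]
On $\Sigma$ we have $\vartheta\le-1$, so $\Lambda\le0$. On $\Pi$ we have $\Lambda=H\le0$, and $\Lambda\to0$ at infinity. In $\{z>0\}\setminus\Sigma$, (\ref{bern}) becomes
\[
\Lambda_r=\vartheta\Omega_r+r\Omega_z,\qquad\Lambda_z=\vartheta\Omega_z-r\Omega_r .
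\]
Solve for $\nabla\Omega$ and equate the mixed derivatives. With $D=\vartheta^2+r^2$,
\[
\frac rD(\Lambda_{rr}+\Lambda_{zz})+\left[\Big(\frac rD\Big)_r-\Big(\frac\vartheta D\Big)_z\right]\Lambda_r+\left[\Big(\frac\vartheta D\Big)_r+\Big(\frac rD\Big)_z\right]\Lambda_z=0 .
\]
The function $D$ vanishes only at $he_z$. Near any other point of the axis the first bracket is $3/D+O(r^2)$ and the second is $O(r)$. Hence $\triangle_5\Lambda$ plus a first order term with locally bounded coefficients vanishes in $\{z>0\}\setminus(\Sigma\cup\{he_z\})$. By the maximum principle $\Lambda\le\max\{0,H(he_z)\}$ for $z\ge0$. Restricting (\ref{bern}) to the axis gives
\begin{equation}\label{Haxis}
H(he_z)=2\int_h^\infty\Omega(0,z)\,dz\ge0 .
\end{equation}
Since $\psi$, $z$ and $\Omega$ are nonnegative in the upper half space, (\ref{amick}) follows there, and everywhere by symmetry.
\end{proof}

For these flows $H\le0$ on all of $\Pi$. So $\int_\Pi|p|=k$, $\int_\Pi|U_k|^2\le2k$ and $P\le Ck$. Testing (\ref{weak}) with a field of $\cV$ which is supported in $B_3$ and equals $\phi_z$ (that is, $\phi_\chi$ with $\chi=z$) on $B_{5/2}$ gives $k\le CE_k(3)$. Together with Theorem \ref{morrey},
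\begin{equation}\label{source}
\sup_RE_k(R)\le Ck\le CE_k(3).
\end{equation}

\subsection{Slow Decay of $E$}
\begin{Theorem}\label{slow}
Fix $0<\sigma<1$, and let $R_k$ maximize $R^\sigma E_k(R)$ over $R\ge3$. Then $\sup_kE_k(R_k)<\infty$.
\end{Theorem}
\begin{proof}
Suppose $M=M_k=E_k(R_k)\to\infty$, and rescale by $R_k$. By (\ref{source}), (\ref{envelope}) holds and $k\le CMR_k^\sigma$. The force is now supported in $B_{3/R_k}\subset B_1$, and $\int|x||f|\le Ck/R_k\le CM$.

\textit{Step 1: the head pressure.} For fixed $\rho>0$ we have $\int_{\Pi\setminus B_\rho}|U|^2\le C_\rho M$. This follows from Lemma \ref{plane}(ii) if $R_k\ge6/\rho$, and from the bound $2k\le CMR_k^\sigma$ otherwise. By Lemma \ref{plane}(iii), $\int_K|\Omega|\le C_KM^{1/2}$ for compact $K\subset\{r>0\}$.

Take $h=M^{1/2-\sigma/4}$. Apply Lemma \ref{sharp} with $R_0=h/C_\eta$ and with $CMR_0^{-\sigma}$ in place of $M$. By (\ref{Haxis}),
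\[
H(he_z)\le C_\eta'(Mh^{-\sigma})^{2+\eta}h^{-2}.
\]
At $\eta=0$ the power of $M$ on the right is $1-\sigma/2+\sigma^2/2<1$. So $H(he_z)=o(M)$ for small $\eta$. Also $hM^{1/2}=o(M)$. Inequality (\ref{amick}), which survives the rescaling, gives
\begin{equation}\label{Hsmall}
\int_KH^+=o(M)\qquad\text{for every compact }K\subset\{r>0\}.
\end{equation}

\textit{Step 2: $T$ is supported on the axis.} Let $\kappa$ increase from $0$ on $[0,1]$ to $1$ on $[2,\infty)$, and put
\[
\Phi=\frac{re_r}{\jx},\qquad\Phi_\rho=\kappa\Big(\frac r{\rho\jx}\Big)\Phi .
\]
Then $\dv\Phi_\rho\ge0$ and $|\nabla\Phi_\rho|\le C/\jx$, uniformly for $\rho<1$. Let $\zeta_L\ge0$ be a standard cutoff to $B_L$ with $L\ge1$, and test (\ref{SNS}) with $\zeta_L\Phi_\rho$. The force is vertical and drops out, and the viscous term is $o(M)$. In the term $\int p\,\zeta_L\dv\Phi_\rho$ we use $p\le H^+-\frac12|U|^2$ and (\ref{Hsmall}).

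For the remaining pressure term put $\Xi=\triangle^{-1}(\Phi_\rho\cdot\nabla\zeta_L)$, so that $|\nabla^2\Xi|\le C_\rho L^2(L+|x|)^{-3}$. Using $\int f=0$, $\int|x||f|\le CM$ and (\ref{envelope}),
\[
\left|\int p\,\Phi_\rho\cdot\nabla\zeta_L\right|=\left|\int U\otimes U:\nabla^2\Xi+f\cdot\nabla\Xi\right|\le C_\rho ML^{-\sigma}.
\]
The quadratic term containing $\nabla\zeta_L$ obeys the same bound. Divide by $M$, and let $k\to\infty$, then $L\to\infty$, then $\rho\to0$. Since $1/\jx$ is integrable against $\tr T$ by (\ref{Tgrowth}), dominated convergence gives
\[
\int_{r>0}\nabla\Phi:d\left(T-\tfrac12(\tr T)I\right)\ge0 .
\]
On the other hand, for $u=u^re_r+u^ze_z$,
\[
\nabla\Phi:\left(u\otimes u-\tfrac12|u|^2I\right)=-\frac{(ru^r+zu^z)^2+(2+|x|^2)(u^z)^2}{2\jx^3},
\]
and this form is negative definite when $r>0$. Hence $T=0$ off the axis.

\textit{Step 3: the axis.} Test (\ref{weak}) with $\phi_\chi$, where $\chi=\Theta(z)$ for $r\le1$ and $0\le\Theta\in C_0^\infty(0,\infty)$. The force term is $\int F\Theta\ge0$. So Lemma \ref{axis} gives $\int\Theta'\,d(a-b)\le0$, which means that $a-b$ is a nondecreasing function on $(0,\infty)$. It satisfies $a-b\ge a/2\ge0$, and its integral over $(0,R)$ is $O(R^{1-\sigma})$. It must therefore vanish. Then $T=0$, contradicting (\ref{Tgrowth}).
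\end{proof}

\subsection{Convergence of $U_k$}
\begin{proof}[Proof of Theorem \ref{singular}]
Let $L_k$ be the largest radius with $E_k(L_k)=\epsilon_*$. By (\ref{source}) it exists and exceeds $12$ for large $k$. Lemma \ref{ext} gives $|U_k|\le CL_k|x|^{-2}$ for $|x|\ge L_k$, so $E_k(R)\le CL_k/R$ for $R\ge L_k$.

Fix $\sigma\in(0,1)$. If $R_k\ge L_k$ this bound gives $R_k^\sigma E_k(R_k)\le CL_k^\sigma$. If $R_k\le L_k$ the same follows from Theorem \ref{slow}. With (\ref{source}),
\[
E_k(R)\le C_\sigma(L_k/R)^\sigma\quad\text{for all }R>0,\qquad k\le C_\sigma L_k^\sigma .
\]
In particular $L_k\to\infty$ and $k/L_k\to0$.

Rescale by $L_k$. By Lemma \ref{reg} and the bound $\int_{B_R}|U_k|^2\le C_\sigma R^{1-\sigma}$, the flows converge to a symmetric field $W$, smoothly away from $0$ and strongly in $L^2_{loc}(\R^3)$. Thus $\int_{B_1}|W|^2=\epsilon_*$. The forces have mean zero and $\int|x||f|\le Ck/L_k\to0$, so $W$ satisfies (\ref{weak}) with $f=0$ for every $\phi\in\cV$. We have $|W|\le C|x|^{-2}$ for $|x|\ge1$, and Lemma \ref{reg} gives $|W|\le C_\sigma|x|^{-1-3\sigma}$ for $|x|\le1$. This proves (\ref{Wbound}).

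Finally suppose $\int W\otimes W$ is a multiple of the identity. Expanding the kernel in $W=\cB(W\otimes W)$ gives $W=O(|x|^{-3}\log|x|)$ at infinity. By Lemma \ref{reg}, $\Omega=O(|x|^{-5}\log|x|)$. However $\Omega\ge0$ for $z>0$, and $\Omega\not\equiv0$ by (L). The strong maximum principle and Hopf's lemma give $\Omega\ge c_Rz$ on each upper hemisphere $|x|=R$. The function $\underline\Omega=z|x|^{-11/2}$ satisfies
\[
-\triangle_5\underline\Omega=-\tfrac{11}4z|x|^{-15/2},\qquad|W\cdot\nabla\underline\Omega|\le Cz|x|^{-17/2}\quad\text{for }|x|\ge2,\ z>0,
\]
where we used $|W^z|\le Cz|x|^{-3}$. So it is a subsolution of (\ref{vort}) for large $|x|$, and $\Omega\ge c\underline\Omega$ there. On the axis this contradicts the decay found above.
\end{proof}

\section{Solutions for General Forces}
Seen from far away, a small copy of $W$ acts like a point stress. In Subsection 5.1 we use such point stresses to cancel the error of an approximate solution on each cube of a Whitney decomposition. Subsection 5.2 iterates this step. Fix $q\in[12/5,3)$ and $f\in L^2_\sigma$ satisfying (B), and put
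\[
s=3-q,\qquad\alpha=s/4,\qquad m(x)=\jx^{-n},
\]
where $n$ is an integer with $ns>3$. In Subsection 5.1 the constants $C$ and $c$ depend only on $q$ and $W$.

\subsection{Reducing the Error}
\begin{Definition}
Let $0<\gamma<1$. A \textit{state} $(U,S,\rho,\epsilon)$ consists of a field $U\in L^2_\sigma\cap L^q$, a symmetric matrix field $S$, a $1$-Lipschitz function $\rho:\R^3\to[0,1]$ and a number $\epsilon>0$ such that
\begin{gather*}
U=U_0+\cB(U\otimes U-S),\\
|U|\le\frac\gamma\rho,\qquad|S|\le\frac{\epsilon m}{\rho^2},\qquad N(\rho):=\int m^s\rho^{-q}<\infty .
\end{gather*}
\end{Definition}
Note that $\rho>0$ almost everywhere and $\|S\|_1\le\epsilon N(\rho)$.

\begin{Lemma}\label{step}
There are constants $C_1,C_2\ge1$, independent of $\gamma$, and for each $\gamma$ an $\epsilon_\gamma>0$, with the following property. For every state with $\epsilon\le\epsilon_\gamma$ there is a state $(U',S',\rho',C_1\gamma\epsilon)$ with $\rho'\le\rho$, $N(\rho')\le C_2N(\rho)$ and
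\begin{equation}\label{increment}
\|U'-U\|_t^t\le C\epsilon^{3-t}(\sup\rho)^{q-t}N(\rho)\qquad\text{for }7/4\le t\le q .
\end{equation}
\end{Lemma}
\begin{proof}
\textit{Step 1: point stresses.} By the \textit{moments} of a symmetric matrix valued measure on the unit cube we mean the integrals of its traceless part against monomials of degree at most $n+1$. Let $A=\int W\otimes W$. We claim that the moments of the measures $OAO^T\delta_y$, with $O\in SO(3)$ and $y$ in the open cube, generate all possible moments as a convex cone.

Otherwise some nonzero linear functional is nonnegative on all of them. The average over $O$ of the traceless part of $OAO^T$ is zero, so the functional vanishes on all of them. But these traceless parts are nonzero by Theorem \ref{singular}, and so they span the traceless symmetric matrices by irreducibility. The functional is then zero, which proves the claim.

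We may therefore fix finitely many pairs $(x_i,O_i)$ whose moments have $0$ in the interior of their convex hull. After a small perturbation the $x_i$ are distinct. Fix disjoint balls $D_i$ centered at $x_i$ inside the cube.

\textit{Step 2: one cube.} The maximal dyadic cubes $Q$ with $2\,\mathrm{diam}\,Q\le\inf_Q\rho$ partition $\{\rho>0\}$. On $Q$ the function $\rho$ is comparable to the side $d_Q$, and $m$ is comparable to its value $m_Q$ at the center $x_Q$. Translate and rescale $Q$ to the unit cube, scaling $S$ like a pressure. Then $|S|\le C\epsilon_Q$ on $Q$, where $\epsilon_Q=\epsilon m_Q$. By Step 1 there are $0\le\ell_i\le C\epsilon_Q$ such that $S1_Q+\sum\ell_iO_iAO_i^T\delta_{x_i}$ has vanishing moments. Discard the indices with $\ell_i=0$ and put
\[
W_i(x)=\ell_i^{-1}O_iW\left(O_i^T(x-x_i)/\ell_i\right).
\]
Then $W_i=\cB(W_i\otimes W_i)$ and $\int W_i\otimes W_i=\ell_iO_iAO_i^T$. By (\ref{Wbound}),
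\begin{equation}\label{Wi}
|W_i|\le C\ell_i|x-x_i|^{-2},\qquad|W_i|\le C_\alpha\ell_i^\alpha|x-x_i|^{-1-\alpha}.
\end{equation}
Since $W\otimes W$ is even, the moments of $1_{D_i}W_i\otimes W_i$ and $\ell_iO_iAO_i^T\delta_{x_i}$ differ by $O(\ell_i^2)$. So there is a symmetric polynomial matrix $G_Q$ of size $O(\epsilon_Q^2)$ on $Q$ such that
\[
T_Q=(S+G_Q)1_Q+\sum_i1_{D_i}W_i\otimes W_i
\]
has vanishing moments. Also $\|T_Q\|_1\le C\epsilon_Q$. We obtain
\begin{equation}\label{onecube}
\Big|\cB T_Q-\sum_i1_{D_i}W_i\Big|\le C\epsilon_Q\jx^{-n-4}.
\end{equation}
For large $|x|$ this follows by expanding the kernel. For bounded $|x|$ it follows because $\cB(1_{D_i}W_i\otimes W_i)=W_i+O(\ell_i^2)$, and $|W_i|\le C\ell_i$ outside $D_i$.

\textit{Step 3: summing over the cubes.} Return to the original variables and let $i$ run over the balls of all cubes. The bounds (\ref{Wi}) still hold, now with $\ell_i\le C\epsilon m_Qd_Q$. Put $T=\sum T_Q$ and $G=\sum G_Q1_Q$. The first series converges in $L^1$, since $\sum m_Qd_Q\le CN(\rho)$, and $|G|\le C\epsilon^2m/\rho^2$. Write
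\[
\cB T=Z+v,\qquad Z=\sum_i1_{D_i}W_i .
\]
Summing (\ref{onecube}) gives
\begin{equation}\label{v}
|v(x)|\le C\epsilon\int\frac{m(y)\rho(y)^n}{(\rho(y)+|x-y|)^{n+4}}\,dy\le\frac{C\epsilon\,m(x)}{\rho(x)}.
\end{equation}
In the last step we used two facts. As $\rho\le1$, we have $m(y)\rho(y)^n(\rho(y)+|x-y|)^{-n}\le Cm(x)$. As $\rho$ is $1$-Lipschitz, $\rho(y)+|x-y|\ge\frac12(\rho(x)+|x-y|)$.

Set $U'=U+Z+v$. The balls $D_i$ are disjoint, so $T=S+G+Z\otimes Z$. Hence $U'=U_0+\cB(U'\otimes U'-S')$ with
\begin{equation}\label{Snew}
S'=(U+v)\otimes Z+Z\otimes(U+v)+U\otimes v+v\otimes U+v\otimes v-G .
\end{equation}
For $7/4\le t\le q$ we have $\|W_i\|_t^t\le C\ell_i^{3-t}$ and $t\ge3-t\ge s$. With (\ref{v}) this gives
\[
\|Z\|_t^t+\|v\|_t^t\le C\epsilon^{3-t}\int m^{3-t}\rho^{-t},
\]
which implies (\ref{increment}).

\textit{Step 4: the new length scale.} Put $t_i=\ell_i(C_\alpha/\gamma)^{1/\alpha}$ and
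\[
\rho_i(x)=\tfrac13|x-x_i|\min\left\{1,\left(|x-x_i|/t_i\right)^\alpha\right\},\qquad\rho'=\min\left\{\rho/3,\ \inf_i\rho_i\right\}.
\]
These functions are $1$-Lipschitz. Choose $\epsilon_\gamma$ so small that each $t_i$ is less than the radius of $D_i$, that $\epsilon_\gamma\le\gamma$, and that $|v|\le\gamma/\rho$.

Outside $D_i$ we have $\rho_i=|x-x_i|/3\ge c\rho$. Since $(1+\alpha)q<3$, for $D_i\subset Q$ we have
\[
\int_{D_i}\rho_i^{-q}\le C(d_Q^s+t_i^s)\le Cd_Q^s .
\]
Therefore $N(\rho')\le CN(\rho)+C\sum m_Q^sd_Q^s\le C_2N(\rho)$, with $C_2$ independent of $\gamma$.

By (\ref{Wi}), $|W_i|\le\gamma/(3\rho_i)$. So each of $|U|$, $|v|$, $|Z|$ is at most $\gamma/(3\rho')$, and $|U'|\le\gamma/\rho'$. Also $\rho'\le|x-x_i|$, so (\ref{Wi}) gives $|Z|\le C\epsilon m\rho/\rho'^2$. Insert this, (\ref{v}), $|U|+|v|\le2\gamma/\rho$ and the bound on $G$ into (\ref{Snew}). The result is $|S'|\le C_1\gamma\epsilon m/\rho'^2$.
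\end{proof}

\subsection{Convergence of the Iteration}
\begin{proof}[Proof of Theorem \ref{general}]
If $U\in L^2\cap L^q$ is a weak solution then $U\otimes U\in L^{6/5}$. So $f=-\triangle(U-\cB(U\otimes U))$ is the Laplacian of an $L^2$ field, which is (B). The bound on $\nabla U$ follows from (\ref{mild}).

Conversely assume (B), so that $U_0\in H^2$. Choose $V_0\in\cV$ so close to $U_0$ in $H^2$ that a contraction in $L^2\cap L^\infty$ solves
\[
Y=U_0-V_0+\cB(Y\otimes Y).
\]
Take any $V\in\cV$ and put
\[
U^0=Y+V,\qquad S^0=U^0\otimes U^0-Y\otimes Y-\nabla(V-V_0)-\nabla(V-V_0)^T .
\]
Then $U^0=U_0+\cB(U^0\otimes U^0-S^0)$. The field $U^0$ is bounded, and $S^0$ is bounded with compact support.

Fix $\gamma$ so that $\theta=(C_1\gamma)^sC_2<1$. For small $\lambda>0$, the constant function $\rho^0=\lambda$ and the number $\epsilon_0=\lambda^2(1+\|S^0/m\|_\infty)$ make $(U^0,S^0,\rho^0,\epsilon_0)$ a state with $\epsilon_0\le\epsilon_\gamma$. Lemma \ref{step} produces states $(U^j,S^j,\rho^j,\epsilon_j)$ with
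\[
\epsilon_j=(C_1\gamma)^j\epsilon_0,\qquad N(\rho^j)\le CC_2^j\lambda^{-q}.
\]
Hence $\|S^j\|_1\to0$, and by (\ref{increment})
\[
\|U^{j+1}-U^j\|_t^t\le C(V)\,\theta^j\lambda^{6-3t}\qquad\text{for }7/4\le t\le q .
\]
So $U^j$ converges in $L^2\cap L^q$ to a solution $U$ of (\ref{mild}). Taking $t=7/4$ shows that $\|U-Y-V\|_{7/4}\to0$ as $\lambda\to0$. Since $V\in\cV$ is arbitrary, there are infinitely many solutions.
\end{proof}

\begin{Remark}\label{endpoint}
We justify the claims in Remark \ref{open}. If $U\in L^2\cap L^3$ is a weak solution then (B) holds as above. Write $U=U'+U''$ with $\|U'\|_3$ small and $U''\in L^2\cap L^\infty$. Then $U_0+\cB(U''\otimes U)\in L^3\cap L^4$, and $v\mapsto\cB(U'\otimes v)$ is a contraction on both $L^3$ and $L^4$. Hence $U\in L^4$, and $\nabla U\in L^2$ by (\ref{mild}). If $\|U_0\|_3$ is small there is a solution in $H^1_\sigma$ which is small in $L^3$ \cite{BBIS}, and the energy argument in Lemma \ref{ext} shows that it is the only one in $H^1_\sigma$.

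The iteration above cannot reach $q=3$, because $W\notin L^3$. The argument of Section 3 does reach it, but relies on the symmetry and on the sign of $\Omega$. Whether every $f\in L^2_\sigma$ satisfying (B) has a solution in $H^1_\sigma$ remains open.
\end{Remark}

\end{document}
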